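\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\Csp}{\operatorname{CSP}}
\newcommand{\Cspd}{\operatorname{CSP}^{\Delta}}
\newcommand{\pp}{\langle\Gamma\rangle}
\newcommand{\PP}{\ensuremath{\mathsf P}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}

\title{A dichotomy for closed semilinear constraints}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A semilinear relation over $\Q$ is \emph{closed} if it can be built from non-strict linear inequalities by conjunction and disjunction. We determine the complexity of every constraint satisfaction problem whose constraints are the difference constraints $x\le y+c$, $x\le c$, $x\ge c$, with $c$ in binary, together with finitely many closed semilinear relations. The problem is in \PP\ if the relations lie in one of eight explicit classes, and it is \NP-complete otherwise. Two of the classes are the convex and the median-closed relations. The others are three classes of max-closed relations and their mirror images. The first of these contains the closed tropically convex relations, and its algorithm uses the recent solution of the $\ell_\infty$ contraction problem. The second contains the closed restricted Horn clauses of Bodirsky and Mamino. The third appears to be new. For relations that are not closed, the hardness half of the classification applies to their closures.
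\end{abstract}

\maketitle

\section{Introduction}

A subset of $\Q^k$ is \emph{semilinear} if it is a Boolean combination of half spaces with rational coefficients. Such a set is topologically closed exactly when it is a finite union of polyhedra. A finite set $\Gamma$ of semilinear relations, called a \emph{language}, gives a constraint satisfaction problem $\Csp(\Gamma)$: decide whether a given conjunction of constraints from $\Gamma$ has a rational solution. Bodirsky and Mamino~\cite{BM,BMmedian} set the goal of classifying the complexity of these problems.

In this article we obtain the classification for all closed languages, provided that the most basic numerical constraints are available. These are the \emph{difference constraints}
\[
x\le y+c,\qquad x\le c,\qquad x\ge c\qquad(c\in\Q),
\]
also known as simple temporal constraints~\cite{DMP}. On their own they are solved by a shortest path computation. So we study the following problem.

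\medskip
\noindent$\Cspd(\Gamma)$\\
INSTANCE: variables $x_1,\dots,x_n$, constraints from $\Gamma$, and difference constraints with their constants written in binary.\\
QUESTION: does some point of $\Q^n$ satisfy all the constraints?
\medskip

\noindent This problem is in \NP: guess one polyhedron for each constraint and solve a linear program.

The known tractable cases come from closure properties. If all relations are convex, the problem is linear programming. If they are closed under the componentwise median of three points, a polynomial-time algorithm is given in~\cite{BMmedian}. Relations closed under the componentwise maximum are called \emph{max-closed}. They are tractable over finite domains~\cite{JC}, but over $\Q$ they express the max-atoms problem, given by the constraints $x\le\max(y,z)+c$, and hence mean payoff games. Bodirsky and Mamino~\cite{BM} gave a polynomial-time algorithm for the max-closed fragment of \emph{restricted Horn} clauses. They also placed the \emph{tropically convex} relations, which are max-closed and invariant under translations, in $\NP\cap\text{co-}\NP$. They left the complexity of max-closed constraints in general open. In 2026, OpenAI~\cite{OpenAI} found a polynomial-time algorithm for approximate fixed points of $\ell_\infty$ contractions, and with it for mean payoff and simple stochastic games. This followed a quasi-polynomial algorithm of Soleymani and Farina~\cite{SF}.

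Complete classifications are known at two extremes. One is that of languages containing addition. Bodirsky, Jonsson, and von Oertzen~\cite{BJO} classified the semilinear expansions of linear programming, and Jonsson and Thapper~\cite{JT} those of the relation $x+y=z$. A closed expansion of linear programming is tractable only if it is convex, unless $\PP=\NP$, so the other classes above do not appear there. The other extreme is that of languages definable from the order alone, over $\Q$~\cite{BK} or over $\mathbb Z$~\cite{BMM}, which cannot express a sum or an average. Our setting contains linear programming, median-closed constraints, max-atoms, and stochastic games at once.

\section{Results}

Unless we say otherwise, relations are closed and semilinear. A language has a property if all its relations have it. Vectors are compared componentwise, $\|\cdot\|$ is the maximum norm, $e_j$ is the $j$-th unit vector, $\one=(1,\dots,1)$, and $t^+=\max(t,0)$.

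We need some vocabulary for a semilinear function $f\colon\Q^k\to\Q\cup\{-\infty\}$. Choose finitely many hyperplanes such that, on each open \emph{cell} that they cut out, $f$ is affine or constantly $-\infty$. The affine functions that occur are the \emph{pieces} of $f$. The \emph{coefficients} of a piece are those of its linear part, and its \emph{support} is the set of variables with a non-zero coefficient.

A \emph{wall} is a relatively open facet shared by two cells. It is a \emph{jump} if the functions on its two sides do not agree on it. It is a \emph{ridge} if its two sides carry distinct pieces $L_1,L_2$ and $f=\max(L_1,L_2)$ near it. A ridge is \emph{crossing} if $L_1-L_2$ has both a positive and a negative coefficient. Thus $\max(y,z)$ has a crossing ridge, the ridge of $\max(y,0)$ is not crossing, and $\min(y,z)$ has no ridge.

The \emph{bound functions} of a max-closed relation $R\subseteq\Q^k$ are
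\[
f_i(x)=\max\{y_i\mid y\in R,\ y\le x\}\qquad(1\le i\le k),
\]
where $\max\emptyset=-\infty$. They are semilinear and monotone. Since $R$ is max-closed, $x\in R$ if and only if $x_i\le f_i(x)$ for all $i$.

\begin{definition}\label{def:classes}
A max-closed relation is
\begin{enumerate}
\item \emph{non-expanding} if the coefficients of each piece of its bound functions sum to at most $1$;
\item \emph{uncrossed} if its bound functions have no crossing ridge;
\item \emph{non-contracting} if every non-zero coefficient of a piece of its bound functions is at least $1$, and at each crossing ridge the two pieces have the same support.
\end{enumerate}
\end{definition}

The \emph{mirror image} of $R$ is $\{-x\mid x\in R\}$. It is max-closed if and only if $R$ is min-closed. Our main result is the following.

\begin{theorem}\label{th:main}
Let $\Gamma$ be a finite set of closed semilinear relations. Then $\Cspd(\Gamma)$ is in \PP\ if $\Gamma$ or its mirror image is
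\begin{enumerate}
\item convex, or
\item median-closed, or
\item max-closed and non-expanding, or
\item max-closed and uncrossed, or
\item max-closed and non-contracting.
\end{enumerate}
Otherwise $\Cspd(\Gamma)$ is \NP-complete.
\end{theorem}

The first two conditions are invariant under mirroring, so there are eight classes. Membership in each of them is decidable by quantifier elimination. For the examples, note that if $g$ is monotone and continuous, then the bound functions of $x\le g(y,z)$ are $\min(x,g(y,z))$, $y$, and $z$.

\begin{example}
Closed tropically convex relations are non-expanding, because their bound functions commute with translations. So are $x\le y/2$ and $x\le0\vee y\ge1$, which are not tropically convex.
\end{example}

\begin{example}
A closed restricted Horn clause is a disjunction of inequalities $a^\top x\ge c$ in which at most one coefficient of one disjunct is negative. Such clauses are uncrossed. So is $x\le\max(y+z,0)$, which has two disjuncts with a negative coefficient.
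\end{example}

\begin{example}
The relations $x\le\max(3y+2z,\,2y+3z)$, $x\le y+z$, and $x\le\max(2y,0)$ are non-contracting, so together they are tractable. Adding either $x\le y/2$ or $x\le\max(y,z)$ makes the problem \NP-complete.
\end{example}

No class can be omitted. Each of the following languages satisfies exactly one of the conditions (1)--(5), in this order, and the last three are not min-closed:
\begin{gather*}
\{x+y=z\},\qquad \{x+y=0,\ x\in\{0,1\}\},\qquad \{x\le\max(y,z)\},\\
\{x\le y+z,\ x\le y/2,\ x\in\{0,1\}\},\qquad \{x\le\max(3y+2z,\,2y+3z)\}.
\end{gather*}

The proof has three parts. In Section~\ref{sec:four} we show that a language is \NP-hard unless it is convex, median-closed, max-closed, or min-closed. In Section~\ref{sec:hard} we show that a max-closed language outside the three classes of Definition~\ref{def:classes} is \NP-hard. In Section~\ref{sec:alg} we give algorithms for these three classes. Mirroring preserves difference constraints, and so takes care of min-closed languages. Case~(1) is linear programming. Case~(2) is the main result of~\cite{BMmedian}: median-closed semilinear relations are conjunctions of certain two-variable constraints, which include the difference constraints, and satisfiability of such conjunctions is in \PP. Together these statements prove Theorem~\ref{th:main}.

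In Section~\ref{sect:cor} we derive a dichotomy for finite signatures and a hardness criterion for relations that are not closed. We do not obtain a full dichotomy in the presence of strict inequalities.

Several ideas come from earlier work. Lowering an upper bound on the solutions is the method of Jeavons and Cooper~\cite{JC}. Conditions that change their truth value only once during this descent drive the restricted Horn algorithm of~\cite{BM}. Bellman--Ford arguments for expansive maps are used in interval analysis~\cite{GS,LS}. Lagarias~\cite{La} proved that certain max-closed systems over the integers are \NP-hard, and Chatterjee et al.~\cite{CLSS} proved \NP-hardness for systems of monotone min-max \emph{equations}, which need not be max-closed. One of our reductions hides an arbitrary computation in a small perturbation of a monotone one, in the spirit of Smale~\cite{Smale}, and uses the familiar iterated tent map (see~\cite{Te}).

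\section{Four Closure Properties}\label{sec:four}

\begin{theorem}\label{th:four}
If $\Gamma$ is not convex, not median-closed, not max-closed, and not min-closed, then $\Cspd(\Gamma)$ is \NP-hard.
\end{theorem}

Let $\pp$ be the set of relations definable from $\Gamma$ and the difference constraints by conjunction and existential quantification. Adding finitely many of them to $\Gamma$ does not change the complexity. They are all closed, because projections of polyhedra are polyhedra. In a relation of $\pp$ we may shift any coordinate by a constant, fix it, or confine it to an interval.

A segment is \emph{generic} for a semilinear function if its ends lie in cells and it meets the chosen hyperplanes only in walls. Every segment becomes generic after a suitable arbitrarily small translation. Looking along generic segments shows that a continuous semilinear function without ridges is concave.

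\begin{definition}
A closed semilinear cone is a \emph{germ} if some relation of $\pp$ coincides with it near the origin. A \emph{gate} is a monotone, continuous, positively homogeneous semilinear function $g$ such that $\{(z,x)\mid z\le g(x)\}$ is a germ.
\end{definition}

By shifting, every tangent cone of a relation of $\pp$ is a germ. A cone defined from germs by conjunction and existential quantification is again a germ. Indeed, each of its points $x$ has witnesses of norm $O(\|x\|)$, so we may confine all variables to a small box. Hence the minimum and the constant $0$ are gates, and compositions of gates are gates.

\begin{claim}\label{cl:linear}
Fix $0<\tau<1<\rho$ and $\alpha,\beta>0$. Given rationals $s,t\ge0$, and $N$ in unary, we can construct in polynomial time a composition of the functions $\tau x$, $\rho x$, $\alpha x+\beta y$, and $0$ that computes $s'x+t'y$, where $|s-s'|,|t-t'|\le2^{-N}$.
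\end{claim}

\begin{proof}
Since $sx+ty=\alpha(\frac s\alpha x)+\beta(\frac t\beta y)$, it suffices to approximate $tx$ for $t>0$. Let $C=\max(\rho,1/\tau)$. There is a power $p$ of $\rho$ or of $\tau$, with non-negative exponent $O(1+|\log t|)$, such that $t/(2C)\le\alpha p\le t/2$. Write $tx=\alpha(px)+\beta(t_1x)$. Then $t/2\le\beta t_1\le(1-\frac1{2C})t$. Repeat with $t_1$, and after $m$ steps replace $t_mx$ by $0$. The error in the coefficient is $\beta^mt_m\le(1-\frac1{2C})^mt$. All exponents are polynomially bounded, because $|\log t_m|\le|\log t|+O(m)$.
\end{proof}

For $\sigma\in\{1,-1\}^k$ let $O_\sigma=\{x\mid\sigma_ix_i\ge0\text{ for all }i\}$. A relation $P$ is \emph{$\sigma$-monotone} if $P+O_\sigma=P$. If moreover $P\neq\emptyset$ and $P\neq\Q^k$, its \emph{height function}
\[
h(x)=\max\{t\mid x-t\sigma\in P\}
\]
is finite and continuous. We have $P=\{h\ge0\}$ and $h(x+t\sigma)=h(x)+t$. We cut $\Q^k$ along the hyperplanes where two pieces of $h$ agree, so that the cells are invariant under adding multiples of $\sigma$. Thus every cell and every wall meets the set $\{h=0\}$.

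Suppose that $P\in\pp$. Then each piece of $h$, with linear part $L$, yields the germ $\{L\ge0\}$, and the non-zero coefficients of $L$ have the signs $\sigma$. Each ridge yields a germ $\{L_1\ge0\vee L_2\ge0\}$. Here $L_1$ and $L_2$ are linearly independent, since they are distinct and $L_1(\sigma)=L_2(\sigma)=1$.

\begin{definition}
An \emph{obstruction} of sign $\sigma$ is a $\sigma$-monotone relation $P\in\pp$ that does not contain the origin, but contains a positive multiple of $\sigma_ie_i$ for every $i$.
\end{definition}

\begin{claim}\label{cl:obstruction}
Under the hypothesis of Theorem~\ref{th:four} there are binary obstructions of all four signs, and there is a ternary obstruction.
\end{claim}

\begin{proof}
The relation $x-y\ge1$ and its converse give the two mixed signs.

Let $a,b\in R\in\Gamma$ with $\max(a,b)\notin R$, and shift $R$ so that $\max(a,b)=0$. Consider the system $y\in R$, $y\le0$, and add a minimal set of bounds $y_i\ge0$ that makes it unsatisfiable. Each single bound is satisfied by $a$ or by $b$, so the set has at least two members. Replace two of them by $y_i\ge x_1$ and $y_j\ge x_2$, and quantify $y$ existentially. By minimality, the result is an obstruction of sign $(-1,-1)$. The sign $(1,1)$ is symmetric.

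Now let $a,b,c\in R$ have their median outside $R$, and shift it to $0$. Each of the bounds $y_i\ge0$ and $y_i\le0$ is satisfied by two of the three points, so any two bounds are satisfied by one of them. A minimal set of bounds that is unsatisfiable in $R$ therefore has at least three members. In three of them replace $0$ by a new variable, and quantify $y$.
\end{proof}

\begin{claim}\label{cl:clause}
Let $P$ be an obstruction of sign $\sigma$, and let $w>0$. There is a point $p\notin P$ such that $p+w\sigma_ie_i\in P$ for all $i$.
\end{claim}

\begin{proof}
The points of $w\mathbb Z^k\cap O_\sigma$ outside $P$ form a finite non-empty set. Take one that maximizes $\sigma^\top p$.
\end{proof}

A relation is \emph{disconnected} if it is the union of two disjoint, non-empty, closed semilinear sets.

\begin{claim}\label{cl:sat}
Under the hypothesis of Theorem~\ref{th:four}, if $\pp$ contains a disconnected relation, then $\Cspd(\Gamma)$ is \NP-hard.
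\end{claim}

\begin{proof}
Take a disconnected relation of least arity. If the arity exceeded $1$, each fibre over the first coordinate would lie in one of the two parts. The projection to this coordinate would then be disconnected. So the relation is unary. Intersecting it with an interval and shifting, we obtain $\{0,w\}\in\pp$ for some $w>0$.

Read $0$ as false and $w$ as true. By Claim~\ref{cl:clause}, a suitable shift of an obstruction of sign $\sigma$ excludes exactly one point of $\{0,w\}^k$. It defines the clause whose literals have the signs $\sigma$. By Claim~\ref{cl:obstruction} we obtain all clauses of width two, hence negation, and one clause of width three. This expresses 3SAT.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:four}]
By Claim~\ref{cl:sat} it suffices to derive a contradiction from the assumption that no relation of $\pp$ is disconnected.

\emph{Step 1: no corner $\{\sigma_1x\ge0\vee\sigma_2y\ge0\}$ is a germ.}
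Suppose that one is. Take an obstruction $P$ of sign $-\sigma$ and a small $w>0$. By Claim~\ref{cl:clause}, after a shift, $P$ omits the origin and contains $-w\sigma_1e_1$ and $-w\sigma_2e_2$. The corner meets the box spanned by these two points in the two sides through the origin. The intersection of $P$ with these two sides belongs to $\pp$ and is disconnected.

\emph{Step 2: every obstruction yields a germ $\{L\ge0\}$ in which all variables occur, with the signs of the obstruction.}
To simplify the notation let the sign be $\one$; the argument is the same for all signs. Let $h$ be the height function, and let $N$ be the set of zeros of $h$ whose coordinates are all positive. It contains $-h(0)\one$. Every point close to $N$ can be moved onto $N$ by adding a multiple of $\one$, which does not change its cell. Among the pieces with a cell that meets $N$, choose $L$ with maximal support. Suppose that some $j$ is outside this support.

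Take $q\in N$ in a cell of $L$ such that the ray $\{q+te_j\mid t\ge0\}$ is generic. The obstruction contains a multiple of $e_j$ and $q$ is positive, so $h$ is eventually positive on the ray. Hence there is a first wall at which $L$ gives way to a different piece $L'$. The ray meets this wall in a point of $N$. Since $L'-L$ vanishes on the wall and the ray is transversal to it, $j$ is in the support of $L'$, and the wall is a ridge. The cell of $L'$ meets $N$, so by maximality some $i$ is in the support of $L$ but not in that of $L'$. Fixing all coordinates except $i$ and $j$ turns the germ of the ridge into a corner. This contradicts Step~1.

\emph{Step 3: the normal directions of the half planes that are germs are dense.}
By Step~2 we have germs $y\le-\kappa x$ and $y\ge-\kappa'x$ with $\kappa,\kappa'>0$. They let us flip the sign of any coefficient in a germ $\{L\ge0\}$. If the coefficient of $y$ is positive, we add $y\le-\kappa x$ and quantify $y$, which multiplies the coefficient by $-\kappa$. If it is negative, we use $y\ge-\kappa'x$ instead. So the ternary obstruction provides a gate $\alpha x+\beta y$ with $\alpha,\beta>0$.

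Let $T$ be the set of all $t>0$ such that $tx$ is a gate. It is closed under products and contains $\alpha$ and $\alpha+\beta$, so it contains some $t\ne1$. Flipping both signs in $t^mx-y\ge0$ shows that $\kappa'/(\kappa t^m)\in T$. For large $m$, this number and $t^m$ lie on opposite sides of $1$. By Claim~\ref{cl:linear}, $T$ is dense in the positive rationals. Flipping signs gives density in the other three quadrants.

\emph{Step 4: the contradiction.}
Let $R\in\Gamma$ be non-convex. We claim that $R=\bigcap_\sigma(R+O_\sigma)$. Let $p$ be in the intersection. We show by induction on $m$ that, for every choice of signs $\sigma_{m+1},\dots,\sigma_k$, there is $y\in R$ with $y_i=p_i$ for $i\le m$ and $\sigma_iy_i\le\sigma_ip_i$ for $i>m$. For $m=0$ this is the assumption on $p$. For the step from $m$ to $m+1$, impose the required conditions on all coordinates other than $m+1$. The possible values of $y_{m+1}$ form a relation of $\pp$, hence an interval. By the induction hypothesis it contains a value at most $p_{m+1}$ and a value at least $p_{m+1}$, so it contains $p_{m+1}$. The case $m=k$ gives $p\in R$.

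Consequently some $R+O_\sigma\in\pp$ is non-convex. Its height function is not concave, so it has a ridge. Fixing all but two suitable coordinates, we obtain a germ $\{L_1\ge0\vee L_2\ge0\}$ in the plane, with $L_1,L_2$ independent. By Step~3 there is a germ $\{L\le0\}$ with $L=c_1L_1+c_2L_2$ and $c_1,c_2>0$. For a small box $B$ around the origin and a sufficiently small $\epsilon>0$, the relation
\[
B\cap\{L\le-\epsilon\}\cap\{L_1\ge0\vee L_2\ge0\}
\]
is therefore in $\pp$. Its two parts $L_1\ge0$ and $L_2\ge0$ are non-empty and disjoint, so it is disconnected.
\end{proof}

\section{Hard Max-closed Languages}\label{sec:hard}

\begin{theorem}\label{th:hard}
If $\Gamma$ is max-closed, but fails to be non-expanding, fails to be uncrossed, and fails to be non-contracting, then $\Cspd(\Gamma)$ is \NP-hard.
\end{theorem}

A \emph{circuit} has one input $x$. It is built from a fixed finite set of gates, rational constants, and additions of rational constants. Its nodes may be used more than once.

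\begin{claim}\label{cl:circuit}
The following problem reduces to $\Cspd(\Gamma)$: given a closed bounded interval and circuits $\phi_1,\dots,\phi_m$, decide whether some $x$ in the interval satisfies $x\le\phi_i(x)$ for all $i$.
\end{claim}

\begin{proof}
Choose $\eta>0$ such that the germs of the gates agree with relations of $\pp$ on vectors of norm at most $\eta$. The values of all nodes on the interval are bounded by a number of polynomial bit size. The gates are homogeneous, so by scaling the interval and all constants we may assume that this bound is $\eta$.

Introduce a variable in $[-\eta,\eta]$ for each node. Require each variable other than $x$ to be at most the result of its operation on the variables of its arguments. Confine $x$ to the interval, and require it to be at most each output variable. If $x\le\phi_i(x)$ for all $i$, the true values of the nodes are a solution. Conversely, by monotonicity, in any solution each variable is at most the true value of its node.
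\end{proof}

If $f$ is a bound function of a relation of $\Gamma$, then the relation $z\le f(x)$ is in $\pp$. So the linear part of each piece is a gate, and so is the maximum of the two linear parts at each ridge. We may identify variables of a gate or set them to $0$.

Since $\Gamma$ is not non-expanding, we obtain a gate $\rho x$ with $\rho>1$. A crossing ridge gives a gate $\max(a_1x+b_1y,\,a_2x+b_2y)$ with $a_1>a_2\ge0$ and $b_2>b_1\ge0$. We write it as
\begin{equation}\label{eq:gate}
g(x,y)=\alpha x+\beta_0y+\beta(y-\kappa x)^+,
\end{equation}
where $\alpha=a_1$, $\beta_0=b_1$, $\beta=b_2-b_1$, and $\kappa=(a_1-a_2)/\beta$.

If the two supports differ at some crossing ridge, we can choose the variables so that $\beta_0=0$. Otherwise $\beta_0>0$, and the linear part $\alpha x+\beta_0y$ is a gate. In that case some piece has a coefficient $\tau\in(0,1)$, because $\Gamma$ is not non-contracting, and $\tau x$ is a gate. Theorem~\ref{th:hard} thus follows from the next two lemmas.

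\begin{lemma}
If $\rho x$ with $\rho>1$ is a gate, and so is a function~\eqref{eq:gate} with $\beta_0=0$, then $\Cspd(\Gamma)$ is \NP-hard.
\end{lemma}

\begin{proof}
We reduce from Subset Sum, with positive integers $s_1,\dots,s_n$ and target $T$. The digits of $x$ will encode the subset. We use the flat part of $g$ to read the digits and to give them new, much smaller weights, and then amplify the result with $\rho$.

Fix $\Lambda\ge2$ with $\alpha,\beta,\kappa\in[1/\Lambda,\Lambda]$. Let $K$ be the least power of $\rho$ with $K\ge4\Lambda^{3n}$. Multiplication by $K$ takes $O(n)$ gates. Put $\epsilon=1/(4K\Lambda^{3n})$. For $0\le k\le n$ let $X_k$ be the set of numbers
\[
x=\sum_{j\le k}b_j\epsilon^j+r_k\qquad\text{with }b_j\in\{0,1\}\text{ and }0\le r_k\le2\epsilon^{k+1}.
\]
The representation is unique, and $X_k\subseteq X_{k-1}$ with $r_{k-1}=b_k\epsilon^k+r_k$. For a weight vector $w\in\Q^n$ define on $X_k$
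\[
V_k^w=\sum_{j\le k}b_jw_j,\qquad U_k^w=V_k^w+\beta^kr_k.
\]
We construct circuits that agree with these functions on $X_k$, starting from $V_0^w=0$ and $U_0^w=x$. For $k\geq1$ and a constant $c$, put
\[
E^w_k(c)=g\big(V_{k-1}^{w/\alpha},\ U_{k-1}^{\kappa w/\alpha}-\beta^{k-1}c\big).
\]
The leading digits cancel in the term $y-\kappa x$ of~\eqref{eq:gate}. So on $X_{k-1}$
\[
E^w_k(c)=V_{k-1}^w+\beta^k(r_{k-1}-c)^+,
\]
and in particular $E^w_k(1)=V_{k-1}^w$. Let $\omega=w_k/\beta^k$, and suppose that
\begin{equation}\label{eq:range}
2\epsilon^{k+1}\le\omega\le\epsilon^k/2.
\end{equation}
Then on $X_k$
\begin{align*}
V_k^w&=\min\big(E^w_k(\epsilon^k-\omega),\ E^w_k(1)+w_k\big),\\
U_k^w&=\min\big(E^w_k(0),\ E^w_k(\epsilon^k+2\epsilon^{k+1}-\omega)+2\beta^k\epsilon^{k+1}\big).
\end{align*}
In both lines the first term gives the value when $b_k=0$, and the second when $b_k=1$.

Suppose that $\epsilon^j/2\le Kw_j\le2\epsilon^j$ for all $j$. The recursion for $w$ involves only the weight vectors $\alpha^{-i}\kappa^{l}w$ with $0\le i,l\le n$. By the choice of $K$ and $\epsilon$, they all satisfy~\eqref{eq:range} for every $k$. So the circuits $V_k^w$ and $E_k^w(c)$ are correct and have polynomial size.

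Next we force $x$ into $X_n$. Take $w_j=\epsilon^j/K$ and $S=K\beta^k>1$. On $X_{k-1}$ we have $KE_k^w(c)=x-r_{k-1}+S(r_{k-1}-c)^+$. Choose $c$ with $2\epsilon^{k+1}+S(\epsilon^k-c)=\epsilon^k$, and impose
\[
x\le KE_k^w(c)+2\epsilon^{k+1},\qquad x\le KE_k^w(1)+\epsilon^k+2\epsilon^{k+1}.
\]
Let $x\in X_{k-1}$ and $r=r_{k-1}$. The first condition says $r\le\max\big(2\epsilon^{k+1},\,\epsilon^k+S(r-\epsilon^k)\big)$, that is, $r\le2\epsilon^{k+1}$ or $r\ge\epsilon^k$. The second says $r\le\epsilon^k+2\epsilon^{k+1}$. Together they say that $x\in X_k$. So for $x$ in the interval $X_0$, these conditions for $k=1,\dots,n$ are equivalent to $x\in X_n$.

Finally let $\eta=\epsilon^n/(2\sum_js_j)$ and $w_j^\pm=(\epsilon^j\pm\eta s_j)/K$, and impose
\[
x\le KV_n^{w^+}-\eta T,\qquad x\le KV_n^{w^-}+\eta T.
\]
On $X_n$ these say $r_n\le\pm\eta(\sum_jb_js_j-T)$, for both signs. They hold exactly when $r_n=0$ and $\sum_jb_js_j=T$. Claim~\ref{cl:circuit} completes the reduction.
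\end{proof}

\begin{lemma}
Suppose that $\tau x$ and $\rho x$ are gates, where $0<\tau<1<\rho$. Suppose that a function~\eqref{eq:gate} with $\beta_0>0$ is a gate, and so is $\alpha x+\beta_0y$. Then $\Cspd(\Gamma)$ is \NP-hard.
\end{lemma}

\begin{proof}
We reduce from SAT. Put $t_1(x)=x$ and $t_{k+1}(x)=2-3|t_k(x)|$. The map $t\mapsto2-3|t|$ sends each of the intervals $\pm[\frac13,1]$ onto $[-1,1]$. Hence every sign pattern of $t_1,\dots,t_n$ is attained by some $x\in[-1,1]$ with all $|t_k(x)|\ge\frac13$.

Given a CNF in $n$ variables, represent the $k$-th variable by $t_k$ and its negation by $-t_k$. Let $s(x)$ be the minimum, over the clauses, of the maximum of their literals. If the CNF is satisfiable, then $s(x)\ge\frac13$ for some $x\in[-1,1]$. Otherwise $s(x)\le0$ for all $x$. The function $s$ is computed by a straight-line program of polynomial length that uses sums, scalar multiples, constants, and absolute values.

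For the moment, allow all linear functions with non-negative coefficients as gates. Let $\theta=\beta\kappa/(\alpha+\beta_0\kappa)\in(0,1]$. We can then compute
\begin{align*}
\frac{g(p,\kappa q)+g(q,\kappa p)}{2(\alpha+\beta_0\kappa)}&=\frac{p+q}2+\frac\theta2|p-q|,\\
\theta\min(p,q)+(1-\theta)\frac{p+q}2&=\frac{p+q}2-\frac\theta2|p-q|.
\end{align*}
We represent each intermediate result $v(x)$ of the program by two nodes that compute $x+\delta v(x)$ and $x-\delta v(x)$, for some $\delta>0$. The input is represented by $2x$ and $0$. Convex combinations with $x$ decrease $\delta$ at will. Negation swaps the two nodes, multiplication by a positive scalar changes $\delta$, and adding a constant shifts the nodes. A sum is obtained by averaging, after equalizing $\delta$. Applied to the two nodes for $v$, the displayed functions give $x\pm\theta\delta|v(x)|$. So we obtain a circuit for $x+\delta(s(x)-\frac16)$, where $\delta$ has polynomial bit size.

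The values and Lipschitz constants of its nodes on $[-1,1]$ are at most exponential. By Claim~\ref{cl:linear}, we can replace each linear gate by a composition of actual gates, of polynomial size, and change the output on $[-1,1]$ by less than $\delta/6$. The resulting circuit $\phi$ satisfies $x\le\phi(x)$ somewhere in $[-1,1]$ if and only if the CNF is satisfiable. Claim~\ref{cl:circuit} applies.
\end{proof}

\section{Three Polynomial-time Tractable Fragments}\label{sec:alg}

\begin{theorem}\label{th:alg}
If $\Gamma$ is max-closed and is non-expanding, uncrossed, or non-contracting, then $\Cspd(\Gamma)$ is in \PP.
\end{theorem}

The non-expanding case, and only that case, uses the following result of OpenAI~\cite{OpenAI}, in the form given by Fearnley~\cite[Theorem~4.1]{Fearnley}.

\begin{fact}\label{fact:contraction}
Let $\Phi\colon[0,1]^n\to[0,1]^n$ be given by an oracle and satisfy $\|\Phi(x)-\Phi(y)\|\le\lambda\|x-y\|$, where $\lambda<1$. For $\epsilon>0$, a point $p$ with $\|\Phi(p)-p\|\le\epsilon$ can be computed in time polynomial in $n$ and the bit sizes of $\lambda$ and $\epsilon$.
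\end{fact}

We also use the standard size bounds of linear programming~\cite[Chapter~10]{Schrijver}. They apply to every polyhedron obtained by choosing one disjunct in each constraint. Thus a satisfiable instance has a solution of polynomial bit size. Moreover, suppose that a conjunction of closed constraints involves a common variable $\delta\ge0$. Then the least feasible value of $\delta$ is either $0$ or at least $2^{-N}$, where $N$ is polynomial in the size of the conjunction. We call this the \emph{gap bound}.

A \emph{threshold} of a bound function is an affine function $H$, with non-negative coefficients, whose zero set is the hyperplane spanned by a jump or by a non-crossing ridge. We fix one for each such hyperplane. For a non-crossing ridge it exists by definition. For a jump it exists by monotonicity: if the normal vector had coefficients of both signs, the wall could be crossed in both directions by increasing a coordinate, and the two sides would agree on it.

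\begin{lemma}\label{lem:region}
Let $f$ be a bound function of a max-closed relation $R$, and let $f(u)$ be finite. Let $C$ be the set of all $x$ such that $H(x)\ge0\Leftrightarrow H(u)\ge0$ for every threshold $H$ of $f$. Then $f$ is finite on $C$, and the following hold.
\begin{enumerate}
\item If $R$ is non-expanding, then $f$ is $1$-Lipschitz on $C$.
\item If $R$ is uncrossed, then on $C$ the function $f$ is the minimum of the pieces that occur in $C$.
\item Let $R$ be non-contracting, and let $x'\le x$ be points of $C$ with $f(x')<f(x)$. Then there is $j$ with $x'_j<x_j$ such that
\[
f(z)\le f(x')-(x'_j-z_j)\qquad\text{for all }z\in C\text{ with }z\le x'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $C$ is convex, and it contains every point that lies componentwise between two of its points. Let $\xi$ be a small vector with positive coordinates. For $x\in C$, the point $x+\xi$ is interior to $C$. Also $f(x+\xi)\to f(x)$ as $\xi\to0$, because $f$ is monotone and the relation $z\le f(x)$ is closed. So we may argue with generic segments in the interior of $C$ and pass to the limit.

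Such segments meet no jump, and they meet only crossing ridges. Hence $f$ is finite on $C$ and Lipschitz, with constant $1$ in case~(1). In case~(2) they meet no ridge at all, so $f$ is concave on $C$ and is the minimum of its pieces there.

For~(3), move along a generic segment in a direction $-d$, where $d\ge0$. The rate at which $f$ decreases is positive if and only if the support of the current piece meets that of $d$. At a ridge the support does not change. At any other wall the rate does not drop. So once the rate is positive, it stays positive.

Apply this to the segment from $x+\xi$ to $x'+\xi$. The piece at $x'+\xi$ has in its support some $j$ with $x'_j<x_j$. Apply it again from $x'+\xi$ in the direction $-e_j$. The rate stays positive, hence at least $1$, as long as we remain in $C$. Let $\xi\to0$ along a sequence with the same $j$. We get $f(x'-te_j)\le f(x')-t$ whenever $t\ge0$ and $x'-te_j\in C$. Now take $t=x'_j-z_j$ and use monotonicity.
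\end{proof}

\subsection*{The common part of the algorithms}
Using copies of variables, we may assume that no variable is repeated in a constraint. The difference constraints belong to all three classes. Let $F_i(x)$ be the minimum of $x_i$ and of the bound functions that the constraints provide for the variable $x_i$. Then $F$ is monotone, $F(x)\le x$, and the solutions are the fixed points of $F$.

Choose an integer $D$ of polynomial bit size such that, if the instance is satisfiable, it has a solution $x^*$ with all coordinates in
\[
\mathcal N=\{p/q\mid p,q\in\mathbb Z,\ |p|\le D,\ 1\le q\le D\}.
\]
Call $u$ an \emph{estimate} if $u\ge x^*$. For an unsatisfiable instance every vector counts as an estimate. If $u$ is an estimate, so is $F(u)$.

The \emph{thresholds of the instance} are those of its bound functions, together with the functions $x_i+D$. Their number is linear in the size of the instance. The algorithm keeps an estimate $u\in\mathcal N^n$, initially $D\one$, and rejects if $F(u)$ has a coordinate $-\infty$. Otherwise it considers the polytope
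\[
W=\{x\le u\mid H(x)\ge0\text{ for every threshold }H\text{ with }H(u)\ge0\}.
\]
Every threshold that is negative at $u$ is negative on $W$. So Lemma~\ref{lem:region} applies to each bound function on all of $W$. Note also that $x\in W$ and $x\le y\le u$ imply $y\in W$.

A \emph{round} either accepts correctly or computes an estimate $u'\le u$ outside $W$. In the second case we reject if some $u'_i<-D$. Otherwise we round each $u'_i$ down to $\mathcal N$, using continued fractions, and continue with the result, which is again an estimate. Each such round makes a further threshold negative for good, so the number of rounds is linear. The rounding keeps the bit sizes bounded from one round to the next.

It remains to carry out one round in polynomial time. Within a round we may replace $u$ by any estimate in $W$, since this does not change which thresholds are negative. The following claim is how we leave $W$.

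Let $J$ be a non-empty set of coordinates, and let $p,v\in\Q^J$, with all $v_i>0$. Define $z(t)\in\Q^n$ by $z_i(t)=\min(u_i,\,p_i+tv_i)$ for $i\in J$, and $z_i(t)=u_i$ otherwise. For large $t$ we have $z(t)=u$, and for very negative $t$ some threshold $x_i+D$ is negative at $z(t)$. So there is a least $t_0$ with $z(t_0)\in W$, and it is easy to compute. We call $(J,p,v)$ a \emph{barrier} if
\[
F_i(z(t))<p_i+tv_i\qquad\text{for all }i\in J\text{ and }t\ge t_0.
\]

\begin{claim}\label{cl:barrier}
If $(J,p,v)$ is a barrier, then $F(z(t_0))$ is an estimate outside $W$.
\end{claim}

\begin{proof}
Suppose that $x^*\not\le z(t_0)$, and take the least $t>t_0$ with $x^*\le z(t)$. Then $x_i^*=p_i+tv_i$ for some $i\in J$. But $x_i^*=F_i(x^*)\le F_i(z(t))<p_i+tv_i$, a contradiction. So $z(t_0)$ is an estimate, and hence so is $F(z(t_0))$.

By the strict inequalities at $t_0$, we have $F(z(t_0))\le z(t)$ for $t$ slightly below $t_0$. Since $z(t)\le u$ and $z(t)\notin W$, also $F(z(t_0))\notin W$.
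\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}, non-expanding case]
By Lemma~\ref{lem:region}(1), $F$ is $1$-Lipschitz on $W$. Extend it to all of space by
\[
G_i(x)=\max\{F_i(y)-t\mid y\in W,\ t\ge0,\ y\le x+t\one\}.
\]
The map $G$ is monotone and satisfies $G(x+s\one)\le G(x)+s\one$ for $s\ge0$. So it is $1$-Lipschitz. For a fixed $t$, the best choice of $y$ is $\min(u,x+t\one)$. By the Lipschitz bound on $F$, the best $t$ is the least $t\ge0$ for which this point lies in $W$. Thus $G$ can be evaluated in polynomial time.

Let $K=D+1$ and $\tilde G=\max(G,-K\one)$, so that $-K\one\le\tilde G\le(K-1)\one$. By the gap bound, we can choose $\gamma>0$ of polynomial bit size such that $3\gamma K<1$, and such that the instance is satisfiable whenever $x\le F(x)+3\gamma K\one$ is. The map
\[
\Phi(x)=\gamma K\one+(1-\gamma)\tilde G(x)
\]
is a contraction of $[-K,K]^n$, and the coordinates of $\Phi-\tilde G$ lie in $[\gamma,2\gamma K]$. Use Fact~\ref{fact:contraction}, after rescaling, to compute $p$ with $\|\Phi(p)-p\|\le\gamma/2$. Then
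\[
\tilde G_i(p)<p_i\le\tilde G_i(p)+3\gamma K\qquad\text{for all }i.
\]

Consider the path $z(t)=\min(u,p+t\one)$. If $t_0>0$, then $F_i(z(t))\le G_i(p)+t<p_i+t$ for all $i$ and all $t\ge t_0$. So we have a barrier, and Claim~\ref{cl:barrier} ends the round.

If $t_0\le0$, then $y=z(0)$ lies in $W$ and $G(p)=F(y)$. As $p\ge y\ge-D\one$, each $\tilde G_i(p)$ exceeds $-K$, so $\tilde G(p)=G(p)$. Therefore $y\le p\le F(y)+3\gamma K\one$, and we accept.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}, uncrossed case]
By Lemma~\ref{lem:region}(2), on $W$ each $F_i$ is the minimum of an explicit list of affine functions $\ell$ with non-negative coefficients. By linear programming, find the least $\theta\ge0$ for which
\begin{equation}\label{eq:lp}
x\in W,\qquad x\le F(x)+\theta\one
\end{equation}
is feasible. If $\theta=0$, accept.

Otherwise let $y$ be the greatest solution of~\eqref{eq:lp}. It exists because the solution set is a max-closed polytope, and it is found by maximizing the sum of the coordinates. The point $\max(x^*,y)$ also solves~\eqref{eq:lp}, so $y$ is an estimate. If $F(y)\notin W$, the round is over. Assume therefore that $F(y)\in W$.

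Call a pair $(i,\ell)$ \emph{tight} if $\ell$ is in the list for $F_i$ and $y_i=\ell(y)+\theta$. Let $a_\ell$ be the coefficient vector of $\ell$, and let $I$ be the set of those $i$ that occur in a tight pair. Note that $F_i(y)=y_i-\theta$ for $i\in I$. We claim that no $d\ge0$ supported on $I$ satisfies
\[
d_i-a_\ell^\top d\ge1\qquad\text{for all tight }(i,\ell).
\]
If there were one, then for small $\epsilon>0$ the point $y-\epsilon d$ would lie between $F(y)$ and $y$, hence in $W$. It would solve~\eqref{eq:lp} with $\theta-\epsilon$ in place of $\theta$, contrary to minimality.

By Farkas' lemma we can compute weights $\lambda_{i,\ell}\ge0$ on the tight pairs, not all zero, such that $\sum\lambda_{i,\ell}(e_i-a_\ell)$ is non-positive on $I$. Put $\mu_i=\sum_\ell\lambda_{i,\ell}$ and $I'=\{i\mid\mu_i>0\}$. Let $A$ be the $I'\times I'$ matrix whose $i$-th row is the restriction of $\sum_\ell\lambda_{i,\ell}a_\ell/\mu_i$. Then $A$ is non-negative and $\mu^\top A\ge\mu^\top$, so its spectral radius is at least $1$. By the Perron--Frobenius theorem there is a non-zero $v\ge0$, supported on $I'$, with $Av\ge v$. We find one by linear programming.

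Let $J$ be the support of $v$. For $i\in J$ and $s\ge0$ with $y-sv\in W$, averaging the tight functions for $i$ gives
\[
F_i(y-sv)\le y_i-\theta-s(Av)_i<y_i-sv_i.
\]
Replace $u$ by $y$. The path of $(J,y,v)$ is then $z(t)=y+\min(t,0)v$, and the last display shows that $(J,y,v)$ is a barrier.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:alg}, non-contracting case]
Compute the estimates $u^0=u$ and $u^{k+1}=F(u^k)$ for $k\le n$. Their bit sizes stay polynomial, since the coefficients of the pieces come from a fixed finite set. If one of them leaves $W$, the round is over. If two consecutive ones are equal, accept.

Otherwise choose $i_{n+1}$ with $u^{n+1}_{i_{n+1}}<u^n_{i_{n+1}}$. We construct $i_n,\dots,i_1$ in turn. Suppose that $k\ge1$ and that $i=i_{k+1}$ satisfies $u_i^{k+1}<u_i^k$. Some bound function $f$ for the variable $x_i$ satisfies
\[
f(u^k)=u_i^{k+1}<u_i^k\le f(u^{k-1}).
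\]
Lemma~\ref{lem:region}(3) gives $i_k$ with $u^k_{i_k}<u^{k-1}_{i_k}$ and
\begin{equation}\label{eq:diff}
F_{i_{k+1}}(z)\le z_{i_k}+c_k\qquad\text{for all }z\in W\text{ with }z\le u^k,
\end{equation}
where $c_k=u^{k+1}_{i_{k+1}}-u^k_{i_k}$. The condition in the lemma is a semilinear formula in a bounded number of variables, so $i_k$ can be found in polynomial time.

Two of these $n+1$ indices coincide. Take $l<m$ with $i_l=i_m$ and with $m-l$ least. Then $J=\{i_l,\dots,i_{m-1}\}$ is a simple cycle, and
\[
\sum_{k=l}^{m-1}c_k=u^m_{i_m}-u^l_{i_l}<0.
\]
So we can choose $p\in\Q^J$ with $p_{i_{k+1}}>p_{i_k}+c_k$ for $l\le k<m$. Replace $u$ by $u^{n+1}$, and consider the path $z(t)$ of $(J,p,\one)$. For $t\ge t_0$, inequality~\eqref{eq:diff} gives
\[
F_{i_{k+1}}(z(t))\le p_{i_k}+t+c_k<p_{i_{k+1}}+t.
\]
Hence $(J,p,\one)$ is a barrier.
\end{proof}

\section{Finite Signatures and Strict Inequalities}\label{sect:cor}

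The infinitely many difference constraints can be replaced by four fixed convex relations.

\begin{corollary}\label{cor:finite}
Let $\Gamma$ be a finite set of closed semilinear relations that includes $x=0$, $x\le y+1$, $x\le y-1$, and $x\le(y+z)/2$. Then $\Csp(\Gamma)$ is in \PP\ in the cases listed in Theorem~\ref{th:main}, and it is \NP-complete otherwise.
\end{corollary}

\begin{proof}
It suffices to define $x\le y+c$ by a formula that can be computed from $c$ in polynomial time. The constraints $x\le c$ and $x\ge c$ then follow with the help of $0$. One use of a definition for $c$ gives definitions for $c\pm1$, by composition. It also gives definitions for $2c$ and $c/2$:
\begin{align*}
x\le y+2c&\iff\exists w\,\big(x\le w+c\ \wedge\ w\le(x+y)/2\big),\\
x\le y+c/2&\iff\exists w\,\big(w\le y+c\ \wedge\ x\le(w+y)/2\big).
\end{align*}
This covers all dyadic $c$. For $c=p/q$, let $2^m$ be the least power of $2$ above $q$, and let $\theta=q/2^m$. Following the binary expansion of $\theta$, a chain of $m$ averages defines $w\le(1-\theta)x+\theta y$. Adding $x\le w+p/2^m$ and quantifying $w$ gives $x\le y+p/q$.
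\end{proof}

Bodirsky and Mamino~\cite{BM} exhibit a finite language $\Gamma_0$ from which every max-closed semilinear relation can be defined by conjunction and existential quantification. This includes the four relations above, $x\le\max(y,z)$, and $x\le2y$. By Corollary~\ref{cor:finite}, $\Csp(\Gamma_0)$ is \NP-complete. So their $\NP\cap\text{co-}\NP$ bound does not extend to all max-closed constraints, unless $\NP=\text{co-}\NP$.

Finally, the eight classes also confine the tractable languages that are not closed.

\begin{corollary}
Let $\Gamma$ be any finite set of semilinear relations, and let $\bar\Gamma$ be the set of their topological closures. Unless $\bar\Gamma$ lies in one of the eight classes of Theorem~\ref{th:main}, $\Cspd(\Gamma)$ is \NP-complete.
\end{corollary}

\begin{proof}
We reduce $\Cspd(\bar\Gamma)$ to $\Cspd(\Gamma)$. Replace each constraint $x\in\bar R$ by $y\in R$ and $\|x-y\|\le\delta$, with new variables $y$ and a constant $\delta>0$. If the original instance is satisfiable, so is the new one. If the new one is satisfiable, then so is the closed system with $y\in\bar R$ in place of $y\in R$. By the gap bound, for a sufficiently small $\delta$ of polynomial bit size this system is then also satisfiable with $\delta=0$, which is the original instance.
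\end{proof}

\end{document}
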